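\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\fcal}{\mathcal{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{Sharp regularity for optimal transport across interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interior regularity of optimal transport maps when both densities have jumps of arbitrary size.
In the plane, we prove that the map is $C^{1/3}$ if the interfaces are Lipschitz and $C^{1/2}$ if they are $C^{2,1}$.
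Both exponents are optimal, the second one already for two parabolas.
For polyhedral interfaces, in any dimension, the map is $W^{1,p}$ for every finite $p$ but need not be Lipschitz.
To our knowledge, these are the first estimates for two discontinuous densities whose exponents do not deteriorate as the jumps grow.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Optimal transport looks for the cheapest way of moving one distribution of mass onto another.
The distributions met in practice, such as histograms, images, or patches of fluid, are often discontinuous along hypersurfaces.
The Monge--Amp\`ere equation for the transport potential then becomes a transmission problem with two interfaces.
One of them is fixed.
The other is the preimage of the discontinuity set of the target density, and is therefore a free boundary.

\medskip

The classical theory covers two extreme situations.
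For continuous positive densities, the optimal map is H\"older continuous with every exponent below one~\cite{C2}.
For densities that are only bounded above and below, it is H\"older continuous with some exponent~\cite{C3}, which tends to zero as the ratio of the bounds grows~\cite{W}.
Piecewise continuous densities with large jumps have so far been covered only by the second result.

\medskip

Here we show that the geometry of the interfaces can take the place of continuity.
In the plane, we find the optimal exponents for polygonal, smooth, and Lipschitz interfaces.
They are, respectively, any number below $1$, exactly $1/2$, and $1/3$.

\subsection{Main results}

Let $\Omega$ and $\Omega^{*}$ be open sets in $\R^n$, carrying densities $f$ and $g$ with
\[
0<\lambda \leq f \leq \Lambda \quad \text{ in } \Omega \qquad \text{ and } \qquad \lambda \leq g \leq \Lambda \quad \text{ in } \Omega^{*}.
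\]
For the quadratic cost, the optimal map is the gradient $T=\nabla u$ of a convex function~\cite{B}, and
\begin{equation}
\label{eq:ot}
\det D^2 u = \frac{f(x)}{g(\nabla u)} \quad \text{ in } \Omega, \qquad \nabla u(\Omega)=\Omega^{*}.
\end{equation}
We consider solutions for which $T\colon \Omega\to\Omega^{*}$ is a homeomorphism (see Definition~\ref{def:sol}).
This is automatic for bounded convex domains~\cite{C4}.
For arbitrary bounded open sets, it holds after removing relatively closed null sets~\cite{FK}.

\medskip

We say that a planar density $f$ is \emph{piecewise continuous across a Lipschitz interface} if every point has a neighborhood $U$ where, in suitable orthonormal coordinates,
\begin{equation}
\label{eq:piecewise}
f = f^{+}\chi_{\{x_2>\psi(x_1)\}} + f^{-}\chi_{\{x_2<\psi(x_1)\}} \quad \text{ a.e. in } U,
\end{equation}
with $\psi$ Lipschitz and $f^{\pm}\in C(U)$.
We allow $f^{+}=f^{-}$.
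Interfaces of class $C^{2,1}$ are defined in the same way.

\medskip

Our first result bounds the H\"older exponent from below, whatever the jumps and the Lipschitz constants may be:

\begin{thm}[$C^{1/3}$ regularity for Lipschitz interfaces]
\label{thm:lip}
Let $n=2$ and let $u$ be a solution to~\eqref{eq:ot}.
Assume that $f$ and $g$ are both piecewise continuous across Lipschitz interfaces.

Then $T$ and $T^{-1}$ are locally $C^{\alpha}$ for some $\alpha>1/3$ depending only on $\Lambda/\lambda$.
\end{thm}

Seen from a very eccentric section of $u$, the density $f$ is monotone in one coordinate direction and $g$ is monotone in the other.
The partial Legendre transform turns the transported mass into an adjoint solution of a linear equation whose measurable coefficients inherit this monotonicity.
The main step is to build a singular subsolution of this equation in a quadrant, decaying exactly like $|z|^{-2}$ for every value of $\Lambda/\lambda$.
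We obtain it from the hitting times of two one-dimensional diffusions, whose speeds are selected by a fixed point argument (Section~\ref{sec:barrier}).

\medskip

Our second result concerns flat interfaces.
It holds in every dimension and allows arbitrary junctions:

\begin{thm}[$W^{1,p}$ regularity for polyhedral interfaces]
\label{thm:poly}
Let $n\geq 2$ and let $u$ be a solution to~\eqref{eq:ot}.
Assume that, almost everywhere,
\begin{equation}
\label{eq:mix}
f=\sum_{i=1}^{N} f_i\,\chi_{K_i} \qquad \text{ and } \qquad g=\sum_{i=1}^{N} g_i\,\chi_{K_i^{*}},
\end{equation}
where $K_i,K_i^{*}\subset\R^n$ are convex sets and $f_i\in C(\Omega)$, $g_i\in C(\Omega^{*})$ are nonnegative.

Then $T$ and $T^{-1}$ are locally $C^{\alpha}$ and $W^{1,p}$ for all $\alpha<1$ and $p<\infty$.
\end{thm}

\begin{rem}
The sets $K_i$ may overlap.
Hence~\eqref{eq:mix} includes every density that is continuous on each closed cell of a finite polyhedral partition, as well as convex inclusions that are denser than their surroundings.
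The map need not be Lipschitz, even for piecewise constant $f$ and constant $g$ (Proposition~\ref{prop:notlip}).
\end{rem}

The proof adapts the monotonicity formula of Collins--Tong~\cite{CT} to sums of the form~\eqref{eq:mix}.
Each convex set creates an error only near one scale, and the remaining dissipation controls how fast the sections change shape.

\medskip

Combining the two arguments, we obtain our third result:

\begin{thm}[$C^{1/2}$ regularity for smooth interfaces]
\label{thm:smooth}
Let $n=2$ and let $u$ be a solution to~\eqref{eq:ot}.
Assume that $f$ and $g$ are both piecewise continuous across $C^{2,1}$ interfaces.

Then $T$ and $T^{-1}$ are locally $C^{1/2}$.
\end{thm}

Finally, we show that both planar theorems are optimal:

\begin{thm}[Sharpness]
\label{thm:sharp}
Let $2\leq k<3$.
There are constants $\Lambda>1$ and $c_{\pm}\in\R$ such that, writing $\psi(s)=c_{\pm}|s|^k$ for $\pm s\geq 0$ and
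\[
f(x)=\begin{cases} 1 & \text{ if } x_2<\psi(x_1),\\ \Lambda & \text{ otherwise,}\end{cases}
\qquad\qquad
g(y)=\begin{cases} 1 & \text{ if } y_1<\psi(y_2),\\ \Lambda & \text{ otherwise,}\end{cases}
\]
problem~\eqref{eq:ot} has a solution with $\Omega=\Omega^{*}=\R^2$ satisfying
\[
u_{x_2}(0,x_2)=c\,x_2^{1/k} \quad \text{ for } x_2\geq 0, \qquad c>0.
\]
Moreover, $T$ is not in $W^{1,p}$ near the origin for $p\geq\frac{k+1}{k-1}$.

For $k=2$, we may take $\Lambda=11+8\sqrt2$ and $\psi(s)=-12(\sqrt2-1)s^2$.
\end{thm}

\begin{rem}
By the case $k=2$, the exponent $1/2$ cannot be improved for analytic interfaces, and Theorem~\ref{thm:poly} fails for convex inclusions lighter than their surroundings.
Letting $k\uparrow3$, we see that no exponent above $1/3$ works for all jumps, even for $C^{2,\alpha}$ interfaces with a given $\alpha<1$.
Thus $C^{2,1}$ is the exact threshold in Theorem~\ref{thm:smooth}.
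Restricting to $T^{-1}(B_1)$ gives examples with a bounded convex target, and adding $\frac12(x_3^2+\dots+x_n^2)$ to $u$ gives examples in any dimension.
\end{rem}

We do not know whether curved interfaces admit an exponent independent of the jumps when $n\geq3$.
We also leave open the optimal Sobolev exponents in Theorems~\ref{thm:lip} and~\ref{thm:smooth}.

\subsection{References and state of the art}

The interior theory for~\eqref{eq:ot} is due to Caffarelli~\cite{C1,C2,C3,C4}; see the books~\cite{F,G}.
For densities bounded above and below, De Philippis--Figalli~\cite{DF} proved that $u\in W^{2,1}_{\loc}$.
This was improved to $W^{2,1+\vep}_{\loc}$ in~\cite{DFS,S}, and the sharp integrability has recently been studied in~\cite{LYYZ,X}.
By Wang's examples~\cite{W}, the H\"older and Sobolev gains in this class necessarily vanish as $\Lambda/\lambda\to\infty$.

\medskip

The boundary of a domain is an interface where the density drops to zero, and the results closest to ours concern this case.
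For convex domains, global $C^{1,1-\vep}$ and $W^{2,p}$ estimates were proved by Savin--Yu~\cite{SY} for uniform planar densities, and by Collins--Tong~\cite{CT} for Dini continuous densities in all dimensions.
The monotonicity formula of~\cite{CT} rests on the geometric interpretation of optimal maps in~\cite{KMW}, and a related formula appears in Yuan~\cite{Y}.
We refer to~\cite{CFT} for later developments.
In these works the densities are continuous inside the domains.

\medskip

For a uniform planar source with uniformly convex $C^{1,1}$ holes and a uniform convex target, Mooney--Rakshit~\cite{MR} proved that $u$ is $C^{1,1/2}$ up to the boundary.
Their iteration compares the eccentricity of the sections with the curvature of the holes, and we use the same idea in Section~\ref{sec:smooth}.
Other estimates for nonconvex sources can be found in~\cite{AC,HL}.
In those problems the target density is constant or the exponents are not explicit.
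The new difficulty here is that $g$ also jumps, so that $\log g$ is not concave and the Pogorelov estimates used in~\cite{MR,SY} are unavailable.

\medskip

Theorem~\ref{thm:lip} has a linear counterpart.
Petzoldt~\cite{P} obtained $H^{1+1/4}$ regularity, independently of the jumps, for planar divergence form equations with quasi-monotone piecewise constant coefficients.
His proof estimates Sturm--Liouville eigenvalues at the vertices of a polygonal partition.
Our coefficients are not homogeneous, and we rely instead on the total positivity~\cite{K} and unimodality~\cite{R} of hitting time distributions.

\subsection{Notation}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\chi_E$ for the characteristic function of $E$.
A constant is \emph{universal} if it depends only on $n$, $\lambda$, $\Lambda$, and, where~\eqref{eq:mix} is assumed, on $N$.
Multiplying both densities by the same number does not change $u$, so universal exponents depend on $\lambda$ and $\Lambda$ only through their ratio.

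\medskip

The letters $c$ and $C$ denote positive constants, and $a\approx b$ means $ca\leq b\leq Ca$.
They are universal when we work with normalized entire solutions.
In the proofs of the main theorems, they may also depend on the given solution and on a compact set $\Omega'\subset\Omega$, unless we say otherwise.

\subsection{Outline}
Section~\ref{sec:tools} collects known facts about sections and a compactness lemma.
In Section~\ref{sec:barrier} we construct the singular barrier, which we use in Section~\ref{sec:lip} to prove Theorem~\ref{thm:lip}.
Sections~\ref{sec:poly} and~\ref{sec:smooth} contain the proofs of Theorems~\ref{thm:poly} and~\ref{thm:smooth}.
The examples are given in Section~\ref{sec:examples}.
Appendix~\ref{app:hitting} proves a lemma on one-dimensional diffusions needed in Section~\ref{sec:barrier}.

\section{Framework and basic tools}
\label{sec:tools}

\begin{defn}[Solution]
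\label{def:sol}
A lower semicontinuous convex function $u\colon\R^n\to\R\cup\{+\infty\}$ is a \emph{solution} to~\eqref{eq:ot} if it is $C^1$ in $\Omega$ and $T=\nabla u\colon\Omega\to\Omega^{*}$ is a homeomorphism pushing $d\mu:=f\,dx$ forward to $g\,dy$.
It is \emph{entire} if $\Omega=\Omega^{*}=\R^n$.
\end{defn}

A solution is strictly convex in $\Omega$ and satisfies~\eqref{eq:ot} in the Alexandrov sense.
Its Legendre transform $v$ is a solution with $f$ and $g$ exchanged, and $\nabla v=T^{-1}$.
Our hypotheses are symmetric, so it suffices to prove the theorems for $T$.

\medskip

For $x\in\Omega$ and $t>0$, we define the section, translated to the origin, by
\[
S_t(x)=\{z\in\R^n\colon u(x+z)<u(x)+\nabla u(x)\cdot z+t\},
\]
and we write $S_t=S_t(0)$.
By strict convexity, $\diam S_t(x)\to0$ as $t\downarrow0$, uniformly on compact subsets of $\Omega$.

\begin{thm}[Geometry of sections -- see~\cite{C1,C3,F,G}]
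\label{thm:sections}
Let $u$ be a solution with $x+S_{4t}(x)\Subset\Omega$.
There are universal constants $R$ and $c$, and a matrix $A$, such that
\begin{equation}
\label{eq:john}
|\det A|=t^{n/2}, \qquad B_{1/R}\subset A^{-1}S_t(x)\subset B_R,
\end{equation}
and
\begin{equation}
\label{eq:halving}
(\tfrac12+c)S_t(x)\subset S_{t/2}(x)\subset(1-c)S_t(x).
\end{equation}
\end{thm}

Given $A$ as in~\eqref{eq:john}, we define the \emph{rescaling} of $u$ at $(x,t)$ by
\[
\widetilde u(z)=\frac{u(x+Az)-u(x)-\nabla u(x)\cdot Az}{t}.
\]
It is a solution for the densities
\[
\widetilde f(z)=f(x+Az) \qquad \text{ and } \qquad \widetilde g(y)=g(T(x)+tA^{-\top}y).
\]
It is also \emph{normalized}, meaning that $\widetilde u(0)=0$, $\nabla\widetilde u(0)=0$, and $B_{1/R}\subset\{\widetilde u<1\}\subset B_R$.
We allow the universal constant $R$ to be enlarged finitely many times.

\medskip

In the plane, the singular value decomposition lets us choose a rotation $O$ and $d\geq l>0$ with
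\begin{equation}
\label{eq:axes}
A=O\diag(d,l), \qquad tA^{-\top}=O\diag(l,d), \qquad dl=t, \qquad d\approx\diam S_t(x).
\end{equation}

\begin{thm}[Sobolev estimates -- \cite{DF} and~\cite{C2}]
\label{thm:sobolev}
Every solution belongs to $W^{2,1}_{\loc}(\Omega)$.

For each $p<\infty$ there is $\delta_p>0$ with the following property.
If $u$ is a normalized solution with $S_1\Subset\Omega$, and $\log\det D^2u$ is continuous in $S_1$ with oscillation at most $\delta_p$, then $\|D^2u\|_{L^p(S_{1/2})}$ is bounded in terms of $p$ and universal constants.
\end{thm}

All our blow-up arguments use the next lemma.

\begin{lem}[Compactness]
\label{lem:compact}
There are universal $1<p_1\leq p_2$ such that every normalized entire solution, and also its Legendre transform, satisfies
\begin{equation}
\label{eq:growth}
c\min\{|x|^{p_1},|x|^{p_2}\}\leq u(x)\leq C\max\{|x|^{p_1},|x|^{p_2}\}.
\end{equation}

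Let $\{u_j\}$ be either normalized entire solutions, or rescalings of a fixed solution at $(x_j,t_j)$, with $x_j$ in a compact subset of $\Omega$ and $t_j\to0$.
Along a subsequence, $u_j$ converges in $C^1_{\loc}(\R^n)$ to a normalized entire solution, whose densities are the weak* limits of those of $u_j$.
\end{lem}

\begin{proof}
Iterating~\eqref{eq:halving} gives~\eqref{eq:growth}.
The Legendre transform satisfies the same bounds with the conjugate exponents, so we may adjust $p_1$ and $p_2$ to cover both functions.

\medskip

For rescalings with $t_j\to0$, the bounds hold in balls exhausting $\R^n$.
Hence, in both cases, a subsequence converges locally uniformly to a convex function $u$ satisfying~\eqref{eq:growth} and $\lambda/\Lambda\leq\det D^2u\leq\Lambda/\lambda$.
Its sections are bounded, so $u$ is strictly convex and $C^1$ by~\cite{C1,C3}.
Thus the gradients converge locally uniformly and $\nabla u$ is a homeomorphism of $\R^n$.

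\medskip

Let $\varphi\in C_c(\R^n)$.
By~\eqref{eq:growth} and convexity, for large $j$ the support of $\varphi$ lies in the target of $u_j$, and the support of $\varphi(\nabla u_j)$ lies in a fixed ball.
We may therefore pass to the limit in $\int\varphi(\nabla u_j)f_j\,dx=\int\varphi\,g_j\,dy$.
\end{proof}

Finally, we recall that a convex function separating from its tangent planes by at most $C|z|^{1+\alpha}$ is $C^{1,\alpha}$.
Thus $T$ is $C^{\alpha}_{\loc}$ if, locally uniformly in $x$, the section $S_t(x)$ contains a ball $B_{ct^{1/(1+\alpha)}}$ for small $t$.
By~\eqref{eq:axes}, in the plane and for $0<\beta\leq1/2$,
\begin{equation}
\label{eq:criterion}
\diam S_t(x)\leq Ct^{\beta} \ \text{ locally uniformly in } x \qquad\Longrightarrow\qquad T\in C^{\beta/(1-\beta)}_{\loc}.
\end{equation}

\section{A singular barrier for monotone coefficients}
\label{sec:barrier}

In this section we work in the quadrant $Q=(0,\infty)^2$, with coordinates $z=(s,\tau)$, and we consider the operator
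\begin{equation}
\label{eq:L}
\lcal\zeta=\frac{\zeta_{ss}}{a(s,\tau)}+\frac{\zeta_{\tau\tau}}{b(s,\tau)}.
\end{equation}
For $a=b=1$, the function $s\tau/|z|^4$ is a positive solution vanishing on the axes.
We show that a subsolution with the same decay exists whenever the coefficients are suitably monotone:

\begin{prop}[Singular barrier]
\label{prop:barrier}
Let $a,b\colon Q\to[\lambda,\Lambda]$ be Borel functions, with $a$ nondecreasing in $\tau$ and $b$ nondecreasing in $s$.

There is $\zeta\in C(\overline Q\setminus\{0\})\cap C^1(Q)$, vanishing on the axes and with $\zeta_{ss},\zeta_{\tau\tau}\in L^{\infty}_{\loc}(Q)$, such that $\lcal\zeta\geq0$ a.e. in $Q$,
\begin{equation}
\label{eq:upper}
|\zeta|+|z||\nabla\zeta|+|z|^2(|\zeta_{ss}|+|\zeta_{\tau\tau}|)\leq C|z|^{-2},
\end{equation}
and
\begin{equation}
\label{eq:lower}
\zeta\geq cr^{-2} \quad \text{ in } [r,2r]^2, \text{ for all } r>0.
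\end{equation}
The constants are universal.
\end{prop}

We compare $\lcal$ with an operator in separated variables.
Let
\[
\fcal=\{F\in L^{\infty}(0,\infty)\colon\lambda\leq F\leq\Lambda\},
\]
which is convex, compact, and metrizable in the weak* topology.
The following facts are proved in Appendix~\ref{app:hitting}.

\begin{lem}
\label{lem:hitting}
For $F\in\fcal$ and $\xi\in\R$, the problem $e''=i\xi Fe$ in $(0,\infty)$, $e(0)=1$, has a unique bounded solution $e^F_{\xi}$.
Moreover:
\begin{enumerate}
\item[(i)] $e^F_{\xi}(s)$ is jointly continuous in $(F,s)$, and for $\xi\neq0$
\[
|e^F_{\xi}(s)|+|\xi|^{-1/2}|(e^F_{\xi})'(s)|\leq C\exp(-c|\xi|^{1/2}s).
\]
\item[(ii)] For $s>0$, the function
\[
k^F(t,s)=\frac1{2\pi}\int_{\R}\exp(i\xi t)\,e^F_{\xi}(s)\,d\xi
\]
is a smooth probability density in $t$.
It vanishes for $t\leq0$, is positive for large $t$, and is first nondecreasing and then nonincreasing.
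\item[(iii)] Let $\varphi$ be bounded and continuous, with $\varphi\geq0$ in $[0,t_0]$ and $\varphi\leq0$ in $[t_0,\infty)$.
Set $H(s)=\int_0^{\infty}\varphi(t)k^F(t,s)\,dt$.
Then there are no $0<s_1<s_2$ with $H(s_1)<0<H(s_2)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
For $F,G\in\fcal$, we define
\[
\zeta^{F,G}(s,\tau)=\frac1{2\pi}\int_{\R}\overline{e^F_{\xi}(s)}\,e^G_{\xi}(\tau)\,d\xi,
\qquad
Z^{F,G}(s,\tau)=\frac1{2\pi}\int_{\R}i\xi\,\overline{e^F_{\xi}(s)}\,e^G_{\xi}(\tau)\,d\xi.
\]
By (i), both functions are jointly continuous in $(F,G,z)$ for $z\in\overline Q\setminus\{0\}$.
Omitting the superscripts, we have
\begin{equation}
\label{eq:second}
\zeta_{ss}=-F(s)Z, \qquad \zeta_{\tau\tau}=G(\tau)Z,
\end{equation}
and (i) gives~\eqref{eq:upper}.
Since $\zeta(0,\tau)=k^G(0,\tau)=0$, and similarly for $\tau=0$, the function $\zeta$ vanishes on the axes.

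\medskip

By Plancherel's theorem, in $Q$
\begin{equation}
\label{eq:planch}
\zeta=\int_0^{\infty}k^F(t,s)\,k^G(t,\tau)\,dt,
\qquad
Z=\int_0^{\infty}k^F\,\partial_tk^G\,dt=-\int_0^{\infty}k^G\,\partial_tk^F\,dt.
\end{equation}
Hence $\zeta>0$ in $Q$ by (ii).
Compactness of $\fcal$ gives $\zeta\geq c$ in $[1,2]^2$, and~\eqref{eq:lower} follows from the identity $\zeta^{F,G}(rz)=r^{-2}\zeta^{F(r\cdot),G(r\cdot)}(z)$.

\medskip

It remains to choose $F$ and $G$.
By~\eqref{eq:second},
\begin{equation}
\label{eq:Lzeta}
\lcal\zeta=\frac{(a-F)Z}{a}+\frac{(G-b)Z}{b}.
\end{equation}
This leads us to the set-valued map
\[
\mathcal{T}(F,G)=\big\{(F',G')\in\fcal^2\colon\ (a-F')Z^{F,G}\geq0 \text{ and } (G'-b)Z^{F,G}\geq0 \text{ a.e. in } Q\big\},
\]
where $F'=F'(s)$ and $G'=G'(\tau)$.
Its values are convex.
Its graph is closed, because weak* convergence of $(F,G)$ implies locally uniform convergence of $Z^{F,G}$.

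\medskip

We claim that $\mathcal{T}(F,G)$ is nonempty.
By (ii), we can apply (iii) with $\varphi=\partial_tk^G(\cdot,\tau)$ and with $\varphi=\partial_tk^F(\cdot,s)$.
In view of~\eqref{eq:planch}, we find that:
\begin{itemize}
\item on each horizontal line, the points where $Z>0$ lie to the left of those where $Z<0$;
\item on each vertical line, the points where $Z>0$ lie above those where $Z<0$.
\end{itemize}
Define
\[
F'(s)=\sup\{a(s,\tau)\colon Z(s,\tau)<0\}, \qquad G'(\tau)=\sup\{b(s,\tau)\colon Z(s,\tau)>0\},
\]
with $\sup\emptyset=\lambda$.
These functions are measurable, since by monotonicity of $a$, $b$ and continuity of $Z$ the suprema may be taken over rationals.
Where $Z<0$, we have $a\leq F'$ by definition, and $G'\leq b$ by the first property and the monotonicity of $b$.
Where $Z>0$, we have $b\leq G'$ by definition, and $F'\leq a$ by the second property and the monotonicity of $a$.
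This proves the claim.

\medskip

By the Kakutani--Fan--Glicksberg theorem~\cite{Gl}, a set-valued self-map of a compact convex set in a locally convex space has a fixed point if its graph is closed and its values are nonempty and convex.
For $(F,G)\in\mathcal{T}(F,G)$, both terms in~\eqref{eq:Lzeta} are nonnegative.
\end{proof}

\section{Regularity across Lipschitz interfaces}
\label{sec:lip}

We first apply the barrier to entire solutions with monotone densities.
Theorem~\ref{thm:lip} will then follow by blow-up.

\begin{prop}
\label{prop:monotone}
Let $u$ be a normalized entire solution in $\R^2$.
Assume that $f$ is nondecreasing in $x_2$ and that $g$ is nondecreasing in $y_1$, in the sense of distributions.

There are universal constants $\beta_0>1/4$ and $C$ such that
\[
S_t\subset\{|x_1|\leq Ct^{\beta_0}\} \qquad \text{ for all } t\leq1.
\]
\end{prop}

\begin{proof}
Taking upper limits of averages over small squares, we may assume that $f$ and $g$ are Borel functions with values in $[\lambda,\Lambda]$, monotone on every vertical and every horizontal line, respectively.

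\medskip

\noindent\textbf{Step 1. The adjoint equation.}
By strict convexity and~\eqref{eq:growth}, the map
\[
\Phi(x)=(s,\tau):=(x_1,u_{x_2}(x))
\]
is a homeomorphism of $\R^2$.
Set
\[
m=\Phi_{\#}\mu, \qquad a=f\circ\Phi^{-1}, \qquad b=g\circ T\circ\Phi^{-1}.
\]
Write $y=T(x)$, so that $\tau=y_2$ and $s=v_{y_1}(y)$.
For fixed $s$ the coordinate $x_2$ increases with $\tau$, and for fixed $\tau$ the coordinate $y_1$ increases with $s$.
Hence $a$ is nondecreasing in $\tau$ and $b$ is nondecreasing in $s$.
Since $u_{x_2x_2}>0$ a.e., the measure $m$ is absolutely continuous.

\medskip

The partial Legendre transform $w(s,\tau)=\min_{x_2}\{u(s,x_2)-\tau x_2\}$ is $C^1$, with $w_s=y_1$ and $w_{\tau}=-x_2$.
For $\Psi\in C_c^{\infty}(\R^2)$, changing variables along lines and integrating by parts, we obtain
\[
\begin{split}
\int\frac{\Psi_{ss}}{a}\,dm&=\int\Psi_{ss}(x_1,u_{x_2})\,dx=-\iint w\,\Psi_{ss\tau\tau}\,ds\,d\tau,\\
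\int\frac{\Psi_{\tau\tau}}{b}\,dm&=\int\Psi_{\tau\tau}(v_{y_1},y_2)\,dy=\iint w\,\Psi_{ss\tau\tau}\,ds\,d\tau.
\end{split}
\]
Therefore, with $\lcal$ given by~\eqref{eq:L} in all of $\R^2$,
\begin{equation}
\label{eq:adjoint}
\int\lcal\Psi\,dm=0.
\end{equation}
By mollification, \eqref{eq:adjoint} holds for every $\Psi\in C^1_c(\R^2)$ with $\Psi_{ss}$ and $\Psi_{\tau\tau}$ bounded.

\medskip

\noindent\textbf{Step 2. The mass of balls.}
For $r>0$, let $h(r)$ be the height $t$ for which $\sup_{S_t}|x_1|=r$.
We claim that, for each ball $B\subset\R^2$,
\begin{equation}
\label{eq:mass}
c_B\,h(r)\leq m(rB)\leq C_B\,h(r) \qquad \text{ for all } r>0,
\end{equation}
with constants depending only on $B$, $\lambda$, and $\Lambda$.

\medskip

Let $t=h(r)$.
Multiplying the matrix in~\eqref{eq:john} on the right by an orthogonal matrix and by a universally bounded diagonal one, we may assume that
\[
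A=\begin{pmatrix} r&0\\ *&t/r\end{pmatrix}.
\]
The objects associated with the rescaling at $(0,t)$ then satisfy $\Phi(Ax)=r\widetilde\Phi(x)$, and so $m(rB)=t\,\widetilde m(B)$.
By Lemma~\ref{lem:compact}, the set $\widetilde\Phi^{-1}(B)$ is uniformly bounded and contains a ball of uniform radius.
This gives~\eqref{eq:mass}.

\medskip

\noindent\textbf{Step 3. The test function.}
Let $\zeta$ be given by Proposition~\ref{prop:barrier}, extended by zero outside $Q$.
To improve on the decay rate of $\zeta$, we add Hopf barriers that cross the axes at every scale.

\medskip

Let $z_0=(\frac32,\frac32)$ and $p=2\Lambda/\lambda$.
Fix $\omega\in C^{\infty}(\R^2)$ with
\[
\omega(z)=|z-z_0|^{-p}-2^{-p} \qquad \text{ for } |z-z_0|\geq\tfrac12.
\]
In this region, for any coefficients between $\lambda$ and $\Lambda$,
\[
\lcal\omega\geq p\Big(\frac{p+2}{\Lambda}-\frac2{\lambda}\Big)|z-z_0|^{-p-2}>0.
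\]
Note that $\{\omega>0\}\subset B_5\setminus B_{1/10}$.
In the ball $B^{*}=B_{1/8}((-\frac14,\frac32))$, which does not meet $\overline Q$, we have $\omega\geq c$ and $\lcal\omega\geq c$.

\medskip

Let $r_j=100^{-j}$, and let $\eta$ be a smooth cutoff with $\eta=0$ in $B_{1/2}$ and $\eta=1$ outside $B_1$.
For integers $J>j_0\geq1$, we define
\[
\zeta_0=0, \qquad \zeta_j(z)=\vep_0r_j^{-2}\omega(z/r_j) \quad (j_0\leq j<J), \qquad \zeta_J(z)=\eta(z/r_J)\zeta(z)-C_1.
\]
By~\eqref{eq:upper}, we can fix $C_1\geq1$ so that $\zeta_J\leq-1$ outside $B_1$.
By~\eqref{eq:lower}, we can then fix $\vep_0$ small and $j_0$ large so that
\begin{equation}
\label{eq:hidden}
\zeta_J\geq\zeta_j+1 \quad \text{ in } r_jB_{1/2}(z_0), \qquad j_0\leq j<J.
\end{equation}
All these constants are universal.

\medskip

Let $\mathsf{M}$ be the convolution of the maximum function with a product of even smooth probability densities supported in $[-\delta,\delta]$.
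It is smooth and convex, and its partial derivatives are nonnegative and add up to $1$.
It does not depend on the arguments lying more than $2\delta$ below the maximum, and it equals the maximum if all the other arguments do so.
For a small universal $\delta$, we set
\[
\Psi=\mathsf{M}(\zeta_0,\zeta_{j_0},\dots,\zeta_J).
\]
Then $\Psi=0$ outside $B_1$.
The function $\zeta_J$ affects $\Psi$ only in $\{\zeta_J\geq-2\delta\}$, which is a compact subset of $Q$.
Hence $\Psi$ is admissible in~\eqref{eq:adjoint}, and by convexity $\lcal\Psi\geq\sum_i\partial_i\mathsf{M}\,\lcal\zeta_i$ a.e.

\medskip

By~\eqref{eq:hidden}, each $\zeta_j$ with $j<J$ contributes only where $\lcal\zeta_j\geq0$.
By Proposition~\ref{prop:barrier}, we have $\lcal\zeta_J\geq-Cr_J^{-4}\chi_{B_{r_J}}$ in $Q$.
The sets $\{\zeta_j>0\}$ with $j_0\leq j<J$ are pairwise disjoint, and so $\Psi=\zeta_j$ in $r_jB^{*}$.
Altogether,
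\[
\lcal\Psi\geq c\sum_{j=j_0}^{J-1}r_j^{-4}\chi_{r_jB^{*}}-Cr_J^{-4}\chi_{B_{r_J}}.
\]

\medskip

\noindent\textbf{Step 4. Conclusion.}
Let $q_j=r_j^{-4}h(r_j)$.
Integrating the last inequality against $m$ and using~\eqref{eq:adjoint} and~\eqref{eq:mass}, we get
\[
\sum_{j=j_0}^{J-1}q_j\leq Cq_J \qquad \text{ for all } J>j_0.
\]
Since $q_{j_0}\geq c$ by~\eqref{eq:growth}, the partial sums grow geometrically, and $q_J\geq c(1+1/C)^J$.
As $h$ is increasing, $h(r)\geq cr^{4-\delta_0}$ for $r\leq R$ and some universal $0<\delta_0<1$.
This is the claim, with $\beta_0=1/(4-\delta_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Fix $1/4<\beta<\beta_0$ and a compact set $\Omega'\subset\Omega$.
Write $L(x,t)=\diam S_t(x)$.
We claim that there are $0<\theta<1/2$, $\Gamma>0$, and $t_1>0$ such that, for $x\in\Omega'$ and $t\leq t_1$,
\begin{equation}
\label{eq:step1}
L(x,t)^2\geq\Gamma t \qquad\Longrightarrow\qquad L(x,\theta t)\leq\theta^{\beta}L(x,t).
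\end{equation}

\medskip

Let $\theta$ be universal, to be chosen below.
If no $\Gamma$ and $t_1$ work, then~\eqref{eq:step1} fails along a sequence $x_j\to x_{\infty}$, $t_j\to0$ with $L(x_j,t_j)^2/t_j\to\infty$.
Let $u_j$ be the rescalings given by~\eqref{eq:axes}, with axes $d_j$, $l_j$ and rotations $O_j\to O$.
Then $d_j/l_j\to\infty$, and we may assume that $u_j$ converges to a normalized entire solution $u_{\infty}$.

\medskip

Let $f_0$ be obtained by freezing $f^{\pm}$ at $x_{\infty}$ in~\eqref{eq:piecewise}.
The rescalings of $f$ and $f_0$ have the same weak* limit $f_{\infty}$.
Since $\psi$ is Lipschitz, $f_0$ is nondecreasing along every direction in an open cone.
We pick a direction $e$ in this cone with $e\cdot Oe_2\neq0$.
The rescaling of $f_0$ is nondecreasing along
\[
\Big(\frac{e\cdot O_je_1}{d_j},\frac{e\cdot O_je_2}{l_j}\Big),
\]
and these directions converge to $\pm e_2$.
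Thus $f_{\infty}$ is monotone in $x_2$.
In the target the axes are exchanged, so the same argument shows that $g_{\infty}$ is monotone in $y_1$.
After reflections $(x_i,y_i)\mapsto(-x_i,-y_i)$, Proposition~\ref{prop:monotone} applies to $u_{\infty}$.

\medskip

For large $j$ we have $\{u_j<\theta\}\subset\{u_{\infty}<2\theta\}$.
Therefore, with $C$ universal,
\[
L(x_j,\theta t_j)\leq C\theta^{\beta_0}d_j+Cl_j\leq\big(C\theta^{\beta_0}+o(1)\big)L(x_j,t_j).
\]
This is a contradiction if $C\theta^{\beta_0}<\theta^{\beta}$, and~\eqref{eq:step1} follows.

\medskip

When $t$ is replaced by $\theta t$, the quotient $L(x,t)/t^{\beta}$ either does not increase, or ends up below $\theta^{-\beta}\Gamma^{1/2}t_1^{1/2-\beta}$.
By iteration,
\begin{equation}
\label{eq:quarter}
\diam S_t(x)\leq Ct^{\beta} \qquad \text{ for } x\in\Omega' \text{ and } t\leq t_1.
\end{equation}
Now~\eqref{eq:criterion} gives the theorem, with $\alpha=\beta/(1-\beta)>1/3$.
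\end{proof}

\section{Regularity across polyhedral interfaces}
\label{sec:poly}

We again start with entire solutions, now in any dimension.
It is important that the constant below does not depend on the shape or position of the convex sets.

\begin{prop}
\label{prop:poly}
Let $u$ be a normalized entire solution in $\R^n$.
Assume that~\eqref{eq:mix} holds with nonnegative constants $f_i$ and $g_i$.
Then, for a universal $C$,
\[
\diam S_t\leq Ct^{1/2}\exp\big(C\sqrt{\log(1/t)}\big) \qquad \text{ for all } t\leq1/2.
\]
\end{prop}

\begin{proof}
We discard the sets with empty interior, so that $f_i,g_i\leq\Lambda$.
Write
\[
y=\nabla u(x), \qquad M=D^2u(x), \qquad \phi=x\cdot y.
\]
Then $u(x)\leq\phi(x)\leq u(2x)$, and $\phi\in W^{1,1}_{\loc}$ with $\nabla\phi=y+Mx$ by Theorem~\ref{thm:sobolev}.
By convexity, $\int_{B_r}\|M\|\leq\int_{B_r}\Delta u\leq Cr^{n-1}\sup_{B_r}|\nabla u|$.
Hence~\eqref{eq:growth} gives
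\begin{equation}
\label{eq:moments}
\int(1+|x|)^6(1+|y|+\|M\|)\,e^{-\phi}\,dx\leq C,
\end{equation}
which justifies the integrations by parts below.
Define
\[
H(t)=t^{-n/2}\int e^{-\phi/t}\,d\mu, \qquad D(t)=t^{-n/2-1}\int\big|M^{1/2}x-M^{-1/2}y\big|^2e^{-\phi/t}\,d\mu.
\]
The numbers $H(t)$, $tH'(t)$, and $D(t)$ are the values at $1$ of the corresponding functions for the rescaling at $(0,t)$.
In particular, $H\approx1$.

\medskip

\noindent\textbf{Step 1. Monotonicity.}
Let $t_1,\dots,t_{2N}$ be the numbers $\inf_{K_i}u$ and $\inf_{K_i^{*}}v$.
We claim that, for a universal $\delta>0$,
\begin{equation}
\label{eq:mono}
4tH'(t)+D(t)\leq C\sum_{i\colon t_i>0}\min\{t/t_i,\,t_i/t\}^{\delta}.
\end{equation}
Since $t_i/t$ is also invariant under rescaling, we may assume that $t=1$.

\medskip

Let $z$ be the point of $\overline{K_i}$ closest to the origin.
By convexity, $x-z$ points outward on $\partial K_i$, and so
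\[
0\leq\int_{K_i}\operatorname{div}\big((x-z)e^{-\phi}\big)\,dx=\int_{K_i}(n-x\cdot\nabla\phi+z\cdot\nabla\phi)\,e^{-\phi}\,dx.
\]
Using~\eqref{eq:moments}, and also that $|x|\geq|z|$ in $K_i$, we deduce
\[
\int_{K_i}(x\cdot\nabla\phi-n)\,e^{-\phi}\,dx\leq C\min\{|z|,|z|^{-1}\}.
\]
By~\eqref{eq:growth}, we have $|z|\leq Ct_i^{\delta}$ if $t_i\leq1$, and $|z|\geq ct_i^{\delta}$ if $t_i\geq1$, with $\delta=1/p_2$.
We multiply by $f_i$ and sum over $i$.
Denoting the right-hand side of~\eqref{eq:mono} by $E$, we get
\[
\int(\phi+x\cdot Mx)\,e^{-\phi}\,d\mu\leq nH(1)+E.
\]
We apply the same argument to $v$ and change variables.
Since $D^2v(T(x))=M^{-1}$ a.e., this gives
\[
\int(\phi+y\cdot M^{-1}y)\,e^{-\phi}\,d\mu\leq nH(1)+E.
\]
Now $x\cdot Mx+y\cdot M^{-1}y=2\phi+|M^{1/2}x-M^{-1/2}y|^2$ and $H'(1)=\int(\phi-\frac n2)e^{-\phi}\,d\mu$.
Adding the two inequalities proves~\eqref{eq:mono}.

\medskip

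Each term on the right of~\eqref{eq:mono} has integral $2/\delta$ with respect to $dt/t$.
Since $H\approx1$, it follows that
\begin{equation}
\label{eq:dissip}
\int_0^{\infty}D(t)\,\frac{dt}{t}\leq C.
\end{equation}

\medskip

\noindent\textbf{Step 2. The shape of the sections.}
For a unit vector $\xi$, let
\[
P(t)=t^{-n/2-1}\int(\xi\cdot x)^2e^{-\phi/t}\,dx.
\]
Note that we integrate against Lebesgue measure here.
Rescaling and~\eqref{eq:growth} show that
\[
P(t)\approx t^{-1}\sup_{x\in S_t}(\xi\cdot x)^2.
\]
We claim that
\begin{equation}
\label{eq:drift}
|tP'(t)|\leq C\sqrt{D(t)}\,P(t).
\end{equation}
By rescaling and homogeneity in $\xi$, it suffices to prove this for $t=1$, where $P(1)\approx1$.
The divergence theorem for the field $x(\xi\cdot x)^2e^{-\phi}$ gives
\[
(n+2)P(1)=\int(\xi\cdot x)^2(\phi+x\cdot Mx)\,e^{-\phi}\,dx.
\]
Consequently,
\[
P'(1)=\int(\xi\cdot x)^2\Big(\phi-\frac{n+2}{2}\Big)e^{-\phi}\,dx=\frac12\int(\xi\cdot x)^2\,x\cdot(y-Mx)\,e^{-\phi}\,dx.
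\]
Since $|x\cdot(y-Mx)|\leq(x\cdot Mx)^{1/2}|M^{1/2}x-M^{-1/2}y|$, the Cauchy--Schwarz inequality and~\eqref{eq:moments} yield~\eqref{eq:drift}.

\medskip

Finally, by~\eqref{eq:drift} and~\eqref{eq:dissip},
\[
\log\frac{P(t)}{P(1)}\leq C\int_t^1\sqrt{D(t')}\,\frac{dt'}{t'}\leq C\sqrt{\log(1/t)}.
\]
As $\xi$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix a compact set $\Omega'\subset\Omega$ and a small $\vep>0$.
We claim that there are $0<\theta<1/4$ and $t_1>0$ such that
\begin{equation}
\label{eq:step2}
S_{\theta t}(x)\subset\theta^{1/2-\vep}S_t(x) \qquad \text{ for } x\in\Omega' \text{ and } t\leq t_1.
\end{equation}
Otherwise, for any given $\theta$, the inclusion fails along a sequence $x_j\to x_{\infty}$, $t_j\to0$.
By Blaschke's selection theorem, the characteristic functions of the rescaled convex sets converge in $L^1_{\loc}$, along a subsequence, to those of convex sets (possibly empty).
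The limit $u_{\infty}$ of the rescalings $u_j$ therefore satisfies the assumptions of Proposition~\ref{prop:poly}, with the constants $f_i(x_{\infty})$ and $g_i(T(x_{\infty}))$.
If $\theta$ is small in terms of $\vep$ and universal constants, then for large $j$
\[
\{u_j<\theta\}\subset\{u_{\infty}<2\theta\}\subset\theta^{1/2-\vep}B_{1/R}\subset\theta^{1/2-\vep}\{u_j<1\},
\]
a contradiction.

\medskip

We iterate~\eqref{eq:step2}, use that $|\det A|=t^{n/2}$, and rename $\vep$.
The matrices in~\eqref{eq:john} then satisfy
\[
\|A\|\leq Ct^{1/2-\vep} \qquad \text{ and } \qquad \|A^{-1}\|\leq Ct^{-1/2-\vep}
\]
for $x\in\Omega'$ and small $t$.
Since the gradient of the rescaling is universally bounded in its unit section, we obtain
\begin{equation}
\label{eq:round}
B_{ct^{1/2+\vep}}\subset S_{t/2}(x), \qquad \diam S_t(x)+\diam T(x+S_t(x))\leq Ct^{1/2-\vep}.
\end{equation}
The first inclusion shows that $T\in C^{\alpha}_{\loc}$ for all $\alpha<1$.

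\medskip

The Sobolev estimate now follows from a covering argument, as in~\cite{SY,CT}.
Fix $p$, take $\vep$ with $3(2p+n)\vep<1$, and let
\[
d(x)=\min_i\,\min\{\dist(x,\partial K_i),\,\dist(T(x),\partial K_i^{*})\}.
\]
In a bounded region, the $r$-neighborhood of the boundary of a convex set has measure at most $Cr$.
Since $T$ distorts measure by a bounded factor, the set $\{d\leq r\}$ has measure at most $Cr$ near $\Omega'$.

\medskip

Let $E_k=\{x\in\Omega'\colon2^{-k-1}<d(x)\leq2^{-k}\}$, with $k$ large, and let $t=c\,2^{-3k}$.
By~\eqref{eq:round}, for $x\in E_k$ we have $0<d\leq2^{-k+1}$ in $x+S_t(x)$.
In this set $\log\det D^2u$ is therefore continuous, with oscillation at most $\delta_p$ if $k$ is large.
We apply Theorem~\ref{thm:sobolev} to the rescaling, and use that $\|D^2u\|\leq Ct^{-2\vep}\|D^2\widetilde u\|$.
With $\rho=ct^{1/2+\vep}$, we find
\[
\int_{B_{\rho}(x)}\|D^2u\|^p\leq Ct^{n/2-2p\vep}\leq Ct^{-(2p+n)\vep}|B_{\rho}|.
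\]
Covering $E_k$ by such balls with bounded overlap gives
\[
\int_{E_k}\|D^2u\|^p\leq C\,2^{-k}\,2^{3(2p+n)\vep k},
\]
which is summable in $k$.
The compact set $\Omega'\cap\{d\geq2^{-k_0}\}$ is covered by finitely many sections where Theorem~\ref{thm:sobolev} applies.
Since $\{d=0\}$ is null and $u\in W^{2,1}_{\loc}$, we conclude that $D^2u\in L^p(\Omega')$.
\end{proof}

\section{Regularity across smooth interfaces}
\label{sec:smooth}

By Theorem~\ref{thm:lip}, the sections are never thin enough to detect third order terms of the interfaces.
Each rescaled interface is thus close to a parabola or to a union of lines.
Parabolas appear only in a bounded range of values of the quantity
\[
q(x,t)=\frac{(\diam S_t(x))^3}{t},
\]
and outside that range we can use Proposition~\ref{prop:poly}.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $\Omega'\subset\Omega$ be a closed ball so small that $f$ and $g$ have the form~\eqref{eq:piecewise} in neighborhoods of $\Omega'$ and $T(\Omega')$.
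The interfaces are then the zero sets of $C^{2,1}$ functions $\rho$ and $\rho^{*}$, with $|\nabla\rho|,|\nabla\rho^{*}|\geq1$.
For $x\in\Omega'$, let $\kappa(x)\geq0$ be the absolute curvature at $x$ of the level curve of $\rho$ through $x$.
Let $\kappa^{*}(x)\geq0$ be that of the level curve of $\rho^{*}$ at $T(x)$.

\medskip

We claim that there are $0<\theta<1/4$, $\Gamma>1$, and $t_1>0$ such that, for $x\in\Omega'$ and $t\leq t_1$,
\begin{equation}
\label{eq:step3}
\kappa(x)q(x,t),\ \kappa^{*}(x)q(x,t)\notin[\Gamma^{-1},\Gamma] \qquad\Longrightarrow\qquad q(x,\theta t)\leq q(x,t).
\end{equation}
Let $\theta$ be universal, to be chosen below, and suppose that~\eqref{eq:step3} fails along $x_j\to x_{\infty}$, $t_j\to0$, $\Gamma_j\to\infty$.
Let $u_j\to u_{\infty}$ be the rescalings given by~\eqref{eq:axes}.
By~\eqref{eq:quarter},
\[
d_j\to0 \qquad \text{ and } \qquad d_j^3/l_j=d_j^4/t_j\to0.
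\]

\medskip

We denote by $\rho_i$ and $\rho_{ik}$ the derivatives of $\rho$ at $x_j$ in the frame $O_j$.
Taylor's formula gives, uniformly for $z$ in compact sets,
\[
\rho(x_j+A_jz)=\rho(x_j)+d_j\rho_1z_1+l_j\rho_2z_2+\tfrac12d_j^2\rho_{11}z_1^2+o(l_j),
\]
since the omitted terms are $O(d_jl_j+d_j^3)$.
Let $N_j$ be the largest absolute value of the four coefficients.
Then $N_j\geq cl_j$, because $|\nabla\rho|\geq1$ and $d_j\geq l_j$.
Along a subsequence, $\rho(x_j+A_jz)/N_j$ therefore converges to a nonzero polynomial
\[
\pi(z)=\pi_0+\pi_1z_1+\pi_2z_2+\pi_3z_1^2.
\]
The limiting density equals $f^{\pm}(x_{\infty})$ in $\{\pm\pi>0\}$.

\medskip

We show that $\pi_2\pi_3=0$.
Otherwise, with constants independent of $j$,
\[
N_j\approx l_j, \qquad |\rho_2|\approx1, \qquad |\rho_{11}|\approx l_j/d_j^2, \qquad |\rho_1|\leq Cl_j/d_j=o(l_j/d_j^2).
\]
It follows that
\[
\kappa(x_j)=\frac{|\rho_{11}\rho_2^2-2\rho_{12}\rho_1\rho_2+\rho_{22}\rho_1^2|}{|\nabla\rho|^3}\approx\frac{l_j}{d_j^2}=\frac{t_j}{d_j^3}\approx\frac1{q(x_j,t_j)},
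\]
which is impossible since $\Gamma_j\to\infty$.

\medskip

Hence $\pi$ vanishes on at most two parallel lines, and the limiting density is constant on each of at most three convex sets partitioning the plane.
The same holds in the target, where the two axes are exchanged.
Proposition~\ref{prop:poly}, with $N=3$, gives $\diam\{u_{\infty}<2\theta\}\leq C\theta^{2/5}$.
For large $j$, we obtain
\[
q(x_j,\theta t_j)\leq C\theta^{1/5}q(x_j,t_j)
\]
with $C$ universal.
This is a contradiction if $C\theta^{1/5}<1$, and~\eqref{eq:step3} is proved.

\medskip

Fix $x\in\Omega'$ and let $q_k=q(x,\theta^kt_1)$.
We always have $q_{k+1}\leq q_k/\theta$.
By~\eqref{eq:step3}, the sequence can increase only when $q_k$ lies in one of two intervals, each of logarithmic length at most $2\log\Gamma$.
Every value strictly between $q_0$ and $\sup_kq_k$ is crossed by an increasing step.
All such values thus lie in two intervals of logarithmic length $2\log\Gamma+\log(1/\theta)$, and so
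\[
\sup_kq_k\leq\Gamma^4\theta^{-2}q_0.
\]
This bound does not depend on the curvatures.
Hence $\diam S_t(x)\leq Ct^{1/3}$ uniformly in $\Omega'$, and~\eqref{eq:criterion} gives $T\in C^{1/2}_{\loc}$.
\end{proof}

\section{Singular solutions}
\label{sec:examples}

We construct the examples of Theorem~\ref{thm:sharp} by inverting the partial Legendre transform.
For $0<\sigma<1$, we split the $(s,\tau)$-plane into three sectors:
\[
V=\{s<\min\{-\sigma\tau,\tau\}\}, \qquad V'=\{(s,\tau)\colon(\tau,s)\in V\}, \qquad U=\R^2\setminus\overline{V\cup V'}.
\]
The sector $V$ is bounded by the rays through $(-\sigma,1)$ and $(-1,-1)$, and $U$ contains the first quadrant.

\begin{lem}
\label{lem:example}
Let $k>1$, $\Lambda>1$, and $0<\sigma<1$.
Let $w\in C^1(\R^2)$ be homogeneous of degree $k+1$, with $w(\tau,s)=-w(s,\tau)$.
Assume that $w$ is smooth and $w_{ss}>0$ on each of $\overline U\setminus\{0\}$ and $\overline V\setminus\{0\}$, and that
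\[
\begin{cases}
w_{ss}+w_{\tau\tau}=0 & \text{ in } U,\\
w_{ss}+\Lambda w_{\tau\tau}=0 & \text{ in } V.
\end{cases}
\]
Then the conclusions of Theorem~\ref{thm:sharp} hold for this $k$, with $c_{+}=w_s(-\sigma,1)$ and $c_{-}=w_s(-1,-1)$.
\end{lem}

\begin{proof}
Let $b=1$ in $V$ and $b=\Lambda$ elsewhere.
Let $a=1$ in $V'$ and $a=\Lambda$ elsewhere.
By antisymmetry, in all three sectors we have $w_{ss}>0>w_{\tau\tau}$ and
\begin{equation}
\label{eq:jac}
b\,w_{ss}=-a\,w_{\tau\tau}.
\end{equation}
By strict monotonicity along lines and homogeneity, the maps
\[
X(s,\tau)=(s,-w_{\tau}) \qquad \text{ and } \qquad Y(s,\tau)=(w_s,\tau)
\]
are locally Lipschitz homeomorphisms of $\R^2$.
The function
\[
u(x)=\max_{\tau}\{\tau x_2+w(x_1,\tau)\}
\]
is convex and $C^1$, with $\nabla u=Y\circ X^{-1}$.
The Jacobians of $X$ and $Y$ are $-w_{\tau\tau}$ and $w_{ss}$.
Hence, by~\eqref{eq:jac}, $\nabla u$ pushes $f=a\circ X^{-1}$ forward to $g=b\circ Y^{-1}$.

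\medskip

Since $w_s$ increases with $s$, we have $Y(V)=\{y_1<\psi(y_2)\}$.
Likewise $X(V')=\{x_2<\psi(x_1)\}$, because $-w_{\tau}(s,\tau)=w_s(\tau,s)$.
On $\{x_1=0,\ x_2\geq0\}$ we have $x_2=-w_{\tau}(0,1)\,\tau^k$ and $u_{x_2}=\tau$, where $-w_{\tau}(0,1)>0$.
Finally, $u_{x_2x_2}=-1/w_{\tau\tau}$, so that
\[
\int_{X(B_r)}u_{x_2x_2}^p\,dx=\int_{B_r}|w_{\tau\tau}|^{1-p}\,ds\,d\tau.
\]
The last integral diverges when $(k-1)(p-1)\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
It suffices to define an antisymmetric $w$ in $U$ and to extend it to $V$ so that the gradients agree at $(-\sigma,1)$ and $w(-1,-1)=0$.
The odd reflection across the diagonal is then $C^1$.

\medskip

\noindent\textbf{Case 1.} $k=2$.

\medskip

Let $\sigma=\sqrt2-1$, $\Lambda=11+8\sqrt2$, and
\[
w=\begin{cases}
s^3+3s^2\tau-3s\tau^2-\tau^3 & \text{ in } U,\\
(4-6\sqrt2)s^3+3(8\sqrt2-10)s^2\tau+3(20-14\sqrt2)s\tau^2+(24\sqrt2-34)\tau^3 & \text{ in } V.
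\end{cases}
\]
In $U$ we have $w_{ss}=-w_{\tau\tau}=6(s+\tau)$, while in $V$
\[
w_{ss}=-\Lambda w_{\tau\tau}=6\big((4-6\sqrt2)s+(8\sqrt2-10)\tau\big).
\]
These linear functions are positive on the rays bounding their sectors.
Both polynomials have gradient $(-12\sigma,0)$ at $(-\sigma,1)$.
At $(-1,-1)$, the second one vanishes and has gradient $(-12\sigma,12\sigma)$.
Lemma~\ref{lem:example} therefore applies, with $c_{+}=c_{-}=-12\sigma$.

\medskip

\noindent\textbf{Case 2.} $2<k<3$.

\medskip

Let $\gamma=k+1$, and use polar coordinates measured from the diagonal, $s+i\tau=re^{i(\vartheta+\pi/4)}$.
The harmonic function $w^U=-r^{\gamma}\sin\gamma\vartheta$ is antisymmetric, and
\[
w^U_{\tau}=-\gamma r^{\gamma-1}\sin\big((\gamma-1)\vartheta+\tfrac{\pi}4\big), \qquad w^U_{ss}=\gamma(\gamma-1)r^{\gamma-2}\cos\big((\gamma-2)\vartheta\big).
\]
Since $3<\gamma<4$, the angles $\vartheta_0=\pi/\gamma$ and $\vartheta_1=\pi/(2\gamma-4)$ satisfy
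\[
\pi/4<\vartheta_0<\vartheta_1<\pi/2.
\]
We have $w^U_{ss}>0$ for $|\vartheta|<\vartheta_1$, and $w^U>0$ for $\vartheta_0<\vartheta<\vartheta_1$.

\medskip

For $\vep>0$ and $s<0$, let
\[
w^{\vep}=\frac1{\gamma\vep}\operatorname{Im}\big[(1+i\vep)(-s+i\vep\tau)\big]^{\gamma}.
\]
This function solves $w_{ss}+\vep^{-2}w_{\tau\tau}=0$ and vanishes on the negative diagonal.
As $\vep\downarrow0$, it converges in $C^2_{\loc}(\{s<0\})$ to $w^0=|s|^{\gamma-1}(\tau-s)$, and
\[
w^0_{ss}=(\gamma-1)|s|^{\gamma-3}\big(\gamma|s|+(\gamma-2)\tau\big)>0 \qquad \text{ for } \tau\geq s.
\]
Hence, for small $\vep$, we have $w^{\vep}_{ss}>0$ for $\vartheta_0\leq\vartheta\leq\pi$, and $w^{\vep}>0$ for $\vartheta_0\leq\vartheta\leq\vartheta_1$.

\medskip

Consider the Wronskian $W^{\vep}=w^Uw^{\vep}_{\tau}-w^{\vep}w^U_{\tau}$.
Since $\tau-s=\sqrt2\,r\sin\vartheta$, its limit is given by
\[
\frac{W^0}{|s|^{\gamma-1}r^{\gamma}}=-\sin\gamma\vartheta+\sqrt2\,\gamma\sin\vartheta\,\sin\big((\gamma-1)\vartheta+\tfrac{\pi}4\big).
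\]
At $\vartheta_0$ and $\vartheta_1$, the right-hand side equals, respectively,
\[
\sqrt2\,\gamma\sin\vartheta_0\,\sin(\vartheta_0-\tfrac{\pi}4)>0
\qquad \text{ and } \qquad
(\cos\vartheta_1-\sin\vartheta_1)\big((\gamma-1)\sin\vartheta_1-\cos\vartheta_1\big)<0.
\]
For small $\vep$, the function $W^{\vep}$ thus vanishes on a ray with $\vartheta_0<\vartheta<\vartheta_1$.
This ray passes through a point $(-\sigma,1)$ with $0<\sigma<1$.
Along it, $w^U$ and a positive multiple of $w^{\vep}$ have the same values and the same $\tau$-derivatives, hence the same gradients.
We use these two functions in $U$ and $V$, and apply Lemma~\ref{lem:example} with $\Lambda=\vep^{-2}$.
\end{proof}

To finish, we show that Theorem~\ref{thm:poly} does not extend to $p=\infty$.
The argument is the interior version of the obstruction to $C^{1,1}$ regularity at corners in~\cite{CT,CFT}.

\begin{prop}
\label{prop:notlip}
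Let $n=2$, $0\in\Omega$, $f=1+\chi_Q$ with $Q=(0,\infty)^2$, and $g=1$.
Then no solution to~\eqref{eq:ot} has a Lipschitz gradient near the origin.
\end{prop}

\begin{proof}
Suppose otherwise, and assume that $u(0)=0$ and $\nabla u(0)=0$.
Then $u\leq C|x|^2$ near the origin, and $u\geq c|x|^2$ by~\eqref{eq:john}.
We may thus rescale with $A=\sqrt t\,I$, for a value of $R$ depending on $u$.
By Lemma~\ref{lem:compact}, we obtain an entire solution with the same densities and the same quadratic bounds.

\medskip

For this solution the right-hand side of~\eqref{eq:mono} vanishes, so $H$ is monotone.
A second blow-up gives an entire solution, still called $u$, for which $H$ is constant.
Then $D=0$, that is, $D^2u(x)x=\nabla u(x)$ a.e., and $u$ is homogeneous of degree $2$.

\medskip

In $Q$ and in $\R^2\setminus\overline Q$, the function $u$ is smooth and $\det D^2u$ is constant.
By homogeneity, $D^3u(x,\cdot,\cdot)=0$, so that $D^3u$ is a multiple of $\nu\otimes\nu\otimes\nu$ with $\nu\perp x$.
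Differentiating the equation shows that this multiple is zero.
Hence $u$ is a quadratic form in each of the two regions.
Their gradients agree on two independent rays, so the forms coincide.
This is impossible, since their determinants differ.
\end{proof}

\appendix

\section{Hitting times of one-dimensional diffusions}
\label{app:hitting}

The proof of Lemma~\ref{lem:hitting} uses the following result.

\begin{thm}[Unimodality -- R\"osler~\cite{R}]
\label{thm:rosler}
For a one-dimensional diffusion started at any point, the first passage time to another point has a unimodal distribution.
\end{thm}

Part (iii) of the lemma is an instance of total positivity~\cite{K}.
We include a direct proof based on the maximum principle.

\begin{proof}[Proof of Lemma~\ref{lem:hitting}]
Let $\mathsf{B}$ be a Brownian motion started at $s\geq0$, let $\mathsf{h}$ be its hitting time of $0$, and set
\[
\Theta_s=\frac12\int_0^{\mathsf{h}}F(\mathsf{B}_r)\,dr.
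\]
This is the first passage time from $s$ to $0$ of the diffusion with generator $F^{-1}d^2/ds^2$.
By the Feynman--Kac formula, for $\operatorname{Re}\nu\geq0$ the function $e(s)=\mathbb{E}\exp(-\nu\Theta_s)$ is a bounded solution to
\begin{equation}
\label{eq:ode}
e''=\nu Fe \quad \text{ in } (0,\infty), \qquad e(0)=1.
\end{equation}
Every solution of the differential equation satisfies
\begin{equation}
\label{eq:convex}
(|e|^2)''=2|e'|^2+2(\operatorname{Re}\nu)F|e|^2\geq0.
\end{equation}
For a bounded solution, $|e|$ is therefore nonincreasing.
Applied to a difference, this gives uniqueness.

\medskip

\noindent\textbf{Proof of (i).}
Continuity in $(F,s)$ follows from uniqueness and the Arzel\`a--Ascoli theorem, since $|e|\leq1$ and $|e''|\leq\Lambda|\nu|$.

\medskip

If $|e^F_1(1)|=1$, then $e^F_1$ is constant in $[0,1]$ by~\eqref{eq:convex}, contradicting~\eqref{eq:ode}.
By compactness, $\sup_{F\in\fcal}|e^F_1(1)|<1$.
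Uniqueness gives $e^F_1(s+1)=e^F_1(s)\,e^{F(s+\cdot)}_1(1)$, so $e^F_1$ decays exponentially, uniformly in $F$.
The same holds for its derivative, by the equation and interpolation.
General $\xi$ is reduced to $\xi=1$ by conjugation and the scaling $e^F_{\xi}(rs)=e^{F(r\cdot)}_{r^2\xi}(s)$.

\medskip

\noindent\textbf{Proof of (ii).}
By (i) and Fourier inversion, $k^F(\cdot,s)$ is the density of $\Theta_s$.
It is smooth, with bounded and square integrable derivatives, and it vanishes for $t\leq0$.
It is unimodal by Theorem~\ref{thm:rosler}.
Its support is unbounded because $\Theta_s\geq\lambda\mathsf{h}/2$, so it is positive for large $t$.

\medskip

\noindent\textbf{Proof of (iii).}
We call a function $H$ \emph{ordered} if there are no $0<s_1<s_2$ with $H(s_1)<0<H(s_2)$.
This property is preserved by pointwise limits.
For $\nu>0$ and $j\geq0$, let
\[
p_j(s)=\mathbb{E}\Big[\exp(-\nu\Theta_s)\frac{(\nu\Theta_s)^j}{j!}\Big].
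\]
Differentiating~\eqref{eq:ode} $j$ times in $\nu$, we obtain $p_j''=\nu F(p_j-p_{j-1})$, with $p_{-1}=0$.
Moreover, $p_0(0)=1$ and $p_j(0)=0$ for $j\geq1$.
The $p_j$ are nonnegative and continuous, and they add up to $1$.
By Dini's theorem, the bounded functions
\[
H_i(s)=\sum_{j\geq0}\varphi\Big(\frac{i+j}{\nu}\Big)p_j(s)
\]
are continuous in $[0,\infty)$, and they satisfy
\[
H_i''=\nu F(H_i-H_{i+1}), \qquad H_i(0)=\varphi(i/\nu).
\]

\medskip

If $i>\nu t_0$, then $H_i\leq0$ is ordered.
Let $i\leq\nu t_0$, so that $H_i(0)\geq0$, and assume that $H_{i+1}$ is ordered.
Suppose that $H_i(s_1)<0<H_i(s_2)$ for some $s_1<s_2$.
Let $I_1\ni s_1$ and $I_2\ni s_2$ be the corresponding components of $\{H_i<0\}$ and $\{H_i>0\}$.
\begin{itemize}
\item The function $H_i$ is negative in $I_1$ and vanishes at both endpoints, so it is not concave there.
By the equation, $H_{i+1}<0$ somewhere in $I_1$.
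\item The function $H_i$ is positive and bounded in $I_2$ and vanishes at each finite endpoint, so it is not convex there.
By the equation, $H_{i+1}>0$ somewhere in $I_2$.
\end{itemize}
Since $I_1$ lies to the left of $I_2$, this contradicts that $H_{i+1}$ is ordered.
By downward induction, $H_0$ is ordered.

\medskip

Finally, $H_0(s)=\mathbb{E}\,\varphi(\mathsf{N}(\nu\Theta_s)/\nu)$, where $\mathsf{N}$ is an independent Poisson process of rate $1$.
By the law of large numbers, $H_0(s)\to\mathbb{E}\,\varphi(\Theta_s)=H(s)$ as $\nu\to\infty$.
Hence $H$ is ordered.
\end{proof}

\end{document}
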